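\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
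\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Ordinary primes for cusp forms on $\GL_3$]{Ordinary primes for cohomological cusp forms on $\GL_3$ and\\ rank $3$ Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be a regular algebraic cuspidal automorphic representation of $\GL_n$ over $\Q$. One expects $\pi$ to have infinitely many ordinary primes. We prove this when $n=3$ and $\pi$ occurs in cohomology with trivial coefficients: a positive proportion of the rational primes lie below a prime of the Hecke field at which $\pi$ is ordinary. We do not assume self-duality, the Ramanujan conjecture, or any condition on the Hecke field. For $n=3$ and arbitrary weight, we prove that $\pi$ has a regular refinement of non-critical slope at some prime above $p$, for all $p$ in a set of density $1$. The arguments apply to $3$-dimensional Galois representations of any number field with a real place. They therefore also give ordinary primes over totally real fields, and for rank $3$ pieces of the second cohomology of a variety.
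\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a totally real field and let $\pi$ be a regular algebraic cuspidal automorphic representation of $\GL_3(\A_F)$. After twisting by an integral power of $|\det|$, we may and always do assume that the central character $\epsilon$ of $\pi$ has finite order. The weight of $\pi$ at each real place is then $(k,0,-k)$ for some $k\geq 0$. If $k=0$ at every real place, then $\pi$ occurs in the cohomology of a congruence subgroup with trivial coefficients, and we say that $\pi$ has \emph{weight $0$}. At a prime $v$ of $F$ where $\pi$ is unramified, the Hecke polynomial has the form
\begin{equation}\label{eq:hecke}
P_v(X)=X^3-a_vX^2+\epsilon(v)\N(v)\,\ol{a_v}\,X-\epsilon(v)\N(v)^3.
\end{equation}
The coefficients of these polynomials generate the \emph{Hecke field} $E$, which is a CM field or a totally real number field.

Suppose that $\pi$ has weight $0$. Let $p$ be the residue characteristic of $v$ and let $\lambda\mid p$ be a prime of $E$. We call $\pi$ \emph{$\lambda$-ordinary at $v$} if the roots of $P_v$ have $\lambda$-adic valuations $0,1,2$, where $\N(v)$ is given valuation $1$. By the Newton polygon, this happens exactly when
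\[
\lambda\nmid a_v\quad\text{and}\quad\lambda\nmid\ol{a_v}.
\]
This is ordinarity for the Borel subgroup. Each of the two conditions alone is ordinarity for one of the two standard maximal parabolic subgroups. When $F=\Q$, we call $p$ an \emph{ordinary prime} of $\pi$ if $\pi$ is $\lambda$-ordinary at $p$ for at least one $\lambda\mid p$.

Much of the $p$-adic theory of $\pi$ begins with the choice of such a prime. Examples are Hida's theory of $p$-adic families \cite{Hi}, the study of their rigidity for $\GL_3$ \cite{APS}, and the ordinary automorphy theorems of \cite{ACC,Qi}. The $p$-adic $L$-functions of Loeffler and Williams \cite{LW} require ordinarity for a maximal parabolic subgroup.

A folklore conjecture asserts that every regular algebraic cuspidal representation of $\GL_n(\A_\Q)$ has infinitely many ordinary primes. For modular forms of weight $2$ or $3$, this follows from an argument of Serre, Katz and Ogus \cite{Se81,Og}. For Ramanujan's form $\Delta$, it was proved very recently in \cite{Disc}. When $n=3$, an essentially self-dual $\pi$ is a twist of a symmetric square \cite{Ra}, and the question reduces to $\GL_2$. The other representations are not known in general to come from geometry or to satisfy the Ramanujan conjecture, and we know of no general existence theorem for their ordinary primes.

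Our first theorem settles the conjecture for $\GL_3$ in weight $0$. The second is a substitute for it in all weights, and the third treats totally real fields. We call a rational prime $p$ \emph{$E$-symmetric} if it is unramified in $E$ and every prime of $E$ above $p$ is fixed by complex conjugation. These primes have a positive density $\delta(E)$, by Lemma~\ref{lem:symmetric}. We write $E^+$ for the maximal totally real subfield of $E$.

\begin{theorem}\label{thm:Q}
Let $\pi$ be a regular algebraic cuspidal representation of $\GL_3(\A_\Q)$ of weight $0$, with Hecke field $E$.
\begin{enumerate}[label=\rm{(\arabic*)}]
\item Outside a set of density $0$, every $E$-symmetric prime is an ordinary prime of $\pi$. In particular, the ordinary primes of $\pi$ have lower density at least $\delta(E)>0$.
\item For all $p$ in a set of density $1$ and for each of the two maximal parabolic subgroups, $\pi$ is ordinary for that subgroup at some $\lambda\mid p$.
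\item If $[E^+:\Q]$ is $1$ or an odd prime, then the primes $p$ at which $\pi$ is $\lambda$-ordinary for every $\lambda\mid p$ have positive lower density.
\end{enumerate}
\end{theorem}

Now let $F=\Q$ and let $\pi$ have weight $(k,0,-k)$. A \emph{refinement} of $\pi$ at an unramified prime $p$ is an ordering $(\alpha_1,\alpha_2,\alpha_3)$ of the Satake parameters, normalized so that the roots of $P_p$ are the $p\alpha_i$. It is \emph{regular} if the $\alpha_i$ are distinct. The associated eigenvalues of the two normalized $U_p$-operators are $p^{k+1}\alpha_1$ and $p^{k+1}\alpha_1\alpha_2$. Given an embedding $\ol{\Q}\hookrightarrow\ol{\Q}_p$, the refinement has \emph{non-critical slope} if both eigenvalues have valuation less than $k+1$. This is the hypothesis of the control theorem for overconvergent cohomology \cite{BW}.

\begin{theorem}\label{thm:slope}
Let $\pi$ be a regular algebraic cuspidal representation of $\GL_3(\A_\Q)$ of any weight. For all $p$ in a set of density $1$, there is an embedding $\ol{\Q}\hookrightarrow\ol{\Q}_p$ for which $\pi$ has a regular refinement of non-critical slope at $p$.
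\end{theorem}

\begin{theorem}\label{thm:real}
Let $F$ be totally real and let $\pi$ be a regular algebraic cuspidal representation of $\GL_3(\A_F)$ of weight $0$, with Hecke field $E$.
\begin{enumerate}[label=\rm{(\arabic*)}]
\item The primes $v$ of $F$ at which $\pi$ is $\lambda$-ordinary for some $\lambda\mid\N(v)$ have positive lower density.
\item Suppose that some rational prime splits completely in $F$ and is inert in $E$. Then the rational primes $p$ such that $\pi$ is $\lambda$-ordinary at $v$ for all $v\mid p$ and all $\lambda\mid p$ have positive lower density.
\end{enumerate}
\end{theorem}

\begin{remark}
We compare these theorems with earlier work and record their limits.
\begin{enumerate}[label=(\arabic*)]
\item The argument of Serre, Katz and Ogus shows that a normalized Frobenius trace at a non-ordinary prime is a bounded algebraic integer, and then applies the Chebotarev density theorem. We use this argument, and we carry it out on each connected component of the monodromy group, as Sawin does in \cite{Saw}.
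\item Restricting to primes with a chosen splitting type in the coefficient field is a technique of Suh \cite{Su} and of Wang and Zhang \cite{WZ} in rank $2$. Our use of inert primes in Theorems~\ref{thm:Q}(3) and~\ref{thm:real}(2), including Lemma~\ref{lem:inert}, follows \cite{WZ}.
\item Two difficulties arise for $\GL_3$. First, no Weil bound is available. We use a Rankin--Selberg estimate for every Galois conjugate of $\pi$ instead; integrality and $L$-function estimates were combined earlier by Sarnak \cite{Sar} for Maass forms. Second, one prime $\lambda$ has to avoid both $a_v$ and $\ol{a_v}$, whereas the classical argument treats one trace at a time. For this we use primes whose Frobenius element is a complex conjugation in a suitable finite extension.
\item The closest work that we know in the non-self-dual case is that of Miagkov \cite{Mi}, who proves potential automorphy for the rank $3$ systems of van Geemen and Top \cite{vGT}. These have coefficients in $\Q(i)$ and satisfy the Weil bound. For such a system with large image, ordinarity at almost all inert primes is a direct instance of the classical argument, and we claim no novelty in that case.
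\item We do not prove that the ordinary primes in Theorem~\ref{thm:Q} have density $1$, or that ordinary primes exist when $k>0$. In Theorem~\ref{thm:real}(1), the prime $\lambda$ may depend on $v$.
\end{enumerate}
\end{remark}

\begin{remark}
Ash, Grayson and Green \cite{AGG} found non-self-dual cusp forms of weight $0$ on $\GL_3$ over $\Q$, of levels $53$, $61$, $79$ and $89$. Their Hecke fields are imaginary quadratic. By Theorem~\ref{thm:Q}, each of these forms is ordinary at almost every prime that is inert in its Hecke field, hence at a set of primes of lower density at least $1/2$. If $E$ is a CM field of degree $2d$ whose Galois closure has the largest possible group $(\Z/2\Z)^d\rtimes S_d$, then $\delta(E)=4^{-d}\binom{2d}{d}$. The hypothesis of Theorem~\ref{thm:real}(2) holds for every totally real $F$ when $E$ is $\Q$ or imaginary quadratic.
\end{remark}

The same question can be asked for Galois representations that come from geometry. Here we need neither automorphy nor irreducibility.

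\begin{theorem}\label{thm:geom}
Let $X$ be a smooth projective variety over a number field $F$ that has a real place. Let $V$ be the semisimplification of a $3$-dimensional subquotient of $H^2(X_{\ol{F}},\Ql)$. Assume that
\begin{enumerate}[label=\rm{(\arabic*)}]
\item for all but finitely many $v$, the characteristic polynomial $P_v$ of geometric Frobenius on $V$ has coefficients in a fixed number field $E\subset\Ql$;
\item the Galois action on the Tate twist $V(1)$ has infinite image.
\end{enumerate}
Then the primes $v$ such that the roots of $P_v$ have valuations $0,1,2$ at some prime $\lambda\mid\N(v)$ of $E$ have positive lower density.
\end{theorem}

Condition (2) holds, for instance, when $V$ has three distinct Hodge--Tate weights.

All four theorems are deduced from two statements about a single Galois representation. In both, $F$ and $E\subset\Ql$ are number fields, $S$ is a finite set of primes of $F$, and
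\[
\rho:\Gal(\ol{F}/F)\longrightarrow\GL_n(\Ql)
\]
is continuous, semisimple and unramified outside $S$. We assume that $t_v:=\tr\rho(\Frob_v)$ lies in $E$ for all $v\notin S$. We write $G$ for the Zariski closure of the image of $\rho$. The Weil bound is replaced by the condition
\begin{equation}\label{eq:MS}
\sum_{v\notin S,\ \N(v)\leq x}|\sigma(t_v)|^2\ll\frac{x}{\log x}\qquad\text{for every embedding }\sigma:E\hookrightarrow\CC.
\end{equation}

\begin{theorem}\label{thm:rank3}
Let $n=3$. Suppose that $F$ has a real place and that $E$ is CM or totally real. Assume that
\begin{enumerate}[label=\rm{(\arabic*)}]
\item (unitarity) $\epsilon:=\det\rho$ has finite order, and for $v\notin S$ the characteristic polynomial of $\rho(\Frob_v)$ is
\[
X^3-t_vX^2+\epsilon(v)\,\ol{t_v}\,X-\epsilon(v);
\]
\item (integrality) $a_v:=\N(v)t_v$ lies in $\OO_E$ for all $v\notin S$;
\item (mean square bound) the estimate \eqref{eq:MS} holds;
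\item (infinite image) the group $G$ is infinite.
\end{enumerate}
Then the set
\[
S^{\mathrm{ord}}:=\{v\notin S:\ \lambda\nmid a_v\ol{a_v}\text{ for some prime }\lambda\mid\N(v)\text{ of }E\}
\]
has positive lower density.
\end{theorem}

\begin{theorem}\label{thm:nonint}
Let $n$ be arbitrary and assume \eqref{eq:MS}. Let $Y$ be the union of the connected components of $G$ on which the trace is not constant. Then the set
\[
\{v\notin S:\ \rho(\Frob_v)\in Y\text{ and }t_v\in\OO_E\}
\]
has density $0$.
\end{theorem}

The proof of Theorem~\ref{thm:rank3} and its application to $\pi$ run as follows.
\begin{enumerate}[leftmargin=1.7cm,label=Step \arabic*.]
\item Use \eqref{eq:MS} to confine most integral traces to a finite set, and deduce Theorem~\ref{thm:nonint}. For almost all $v$ with Frobenius in $Y$, this gives a prime $\lambda\mid\N(v)$ that does not divide $a_v$.
\item If the identity component $G^0$ fixes a nonzero vector, take Frobenius in $G^0$. Then $\ol{a_v}=a_v$.
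\item Otherwise, use that an involution in dimension $3$ has nonzero trace to show that the component of complex conjugation lies in $Y$. Take Frobenius in this component, above an $E$-symmetric prime. Then $\ol{\lambda}=\lambda$.
\item Check the hypotheses for the Galois representation of $\pi$. For the sharper density statements, show also that $Y=G$.
\end{enumerate}

\subsection*{Overview}
Section~\ref{sec:fields} contains the facts about primes in CM fields that we need. Section~\ref{sec:galois} treats algebraic monodromy groups and the Galois representations attached to cusp forms on $\GL_3$. Theorems~\ref{thm:nonint} and~\ref{thm:rank3} are proved in Sections~\ref{sec:nonint} and~\ref{sec:rank3}, and the other theorems are deduced in Section~\ref{sec:applications}. The appendix shows that the Galois representation of $\pi$ has infinite image.

\subsection*{Notation}
The letter $F$ denotes a base field and $E$ a coefficient field, with ring of integers $\OO_E$. We use $v$ for a finite prime of $F$, $\N(v)$ for its norm, $p$ for its residue characteristic, and $\lambda$ for a prime of $E$ above $p$. The prime $\ell$ is fixed throughout and is unrelated to $\lambda$. We write $\Frob_v$ for an arithmetic Frobenius element and $\epsilon(v)$ for $\epsilon(\Frob_v)$. The identity component of an algebraic group $G$ is $G^0$.

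Densities are natural densities, with primes ordered by norm. ``Almost all'' means outside a set of density $0$. We use freely that $F$ has $(1+o(1))x/\log x$ primes of norm at most $x$, and that almost all of them have degree $1$.

\section{Lemmas on primes and CM fields}\label{sec:fields}

\subsection{Complex conjugation}
A number field $E$ is CM or totally real if and only if it has an automorphism $a\mapsto\ol{a}$ with $\sigma(\ol{a})=\ol{\sigma(a)}$ for all $\sigma:E\hookrightarrow\CC$. This can be tested on generators.

\begin{lemma}\label{lem:CM}
Suppose that a number field $E$ is generated by elements $a$ for which there is $a'\in E$ with $\sigma(a')=\ol{\sigma(a)}$ for all $\sigma:E\hookrightarrow\CC$. Then $E$ is CM or totally real, and $a'=\ol{a}$.
\end{lemma}
\begin{proof}
The elements $a$ with this property form a subfield, which must be $E$. The element $a'$ is unique, and $a\mapsto a'$ is the required automorphism.
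\end{proof}

\subsection{Symmetric primes}
Let $E$ be CM or totally real. Let $\wt{E}\subset\CC$ be its Galois closure and put $\Gamma=\Gal(\wt{E}/\Q)$. Complex conjugation is a central element $c\in\Gamma$ of order at most $2$. The group $\Gamma$ acts on $\Hom(E,\wt{E})$ by composition.

\begin{lemma}\label{lem:symmetric}
Let $p$ be unramified in $E$ and let $g\in\Gamma$ be a Frobenius element at $p$. Then $p$ is $E$-symmetric if and only if every orbit of $\langle g\rangle$ on $\Hom(E,\wt{E})$ is stable under $c$. This holds when $g=c$. Consequently, the $E$-symmetric primes have a density $\delta(E)\geq 1/|\Gamma|$.
\end{lemma}
\begin{proof}
Let $\mathfrak{P}\mid p$ be a prime of $\wt{E}$ with Frobenius element $g$. The map $\sigma\mapsto\sigma^{-1}(\mathfrak{P})$ induces a bijection between the orbits of $\langle g\rangle$ and the primes of $E$ above $p$. We have $c\sigma(a)=\sigma(\ol{a})$ for $a\in E$. So if $\sigma$ corresponds to $\lambda$, then $c\sigma$ corresponds to $\ol{\lambda}$. This proves the criterion, which is clearly met by $g=c$. The last assertion follows from the Chebotarev density theorem.
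\end{proof}

If $E$ is a CM field and $\Gamma=(\Z/2\Z)^d\rtimes S_d$, the criterion says that every cycle of the signed permutation $g$ is negative. Writing $m(w)$ for the number of cycles of $w\in S_d$, we get $\delta(E)=\frac{1}{d!}\sum_{w}2^{-m(w)}=4^{-d}\binom{2d}{d}$.

\begin{lemma}\label{lem:inert}
If $q=[E^+:\Q]$ is $1$ or an odd prime, then some rational prime is inert in $E$.
\end{lemma}
\begin{proof}
We first find $g\in\Gamma$ of odd order such that $\langle g\rangle$ is transitive on the $q$ embeddings of $E^+$. If $q=1$, take $g=1$. Otherwise the image of $\Gamma$ in $S_q$ is transitive, so it has order divisible by $q$. A Sylow $q$-subgroup of $\Gamma$ then contains an element $g$ that acts as a $q$-cycle.

Since $c$ is central of order at most $2$, the group $\langle cg\rangle$ contains both $c$ and $g$. Two distinct embeddings of $E$ with the same restriction to $E^+$ differ by $c$. Hence $\langle cg\rangle$ is transitive on $\Hom(E,\wt{E})$, and every prime with Frobenius element $cg$ is inert in $E$.
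\end{proof}

\section{Results on Galois representations}\label{sec:galois}

\subsection{Traces on algebraic monodromy groups}
Let $\rho$ be a continuous semisimple representation of $\Gal(\ol{F}/F)$ on $W=\Ql^{\,n}$, unramified outside a finite set $S$. Let $G$ be the Zariski closure of its image. Since $G^0$ is normal in $G$, it also acts semisimply on $W$, so it is reductive.

\begin{lemma}\label{lem:identity}
If $G$ is infinite, then the trace is not constant on $G^0$.
\end{lemma}
\begin{proof}
The nontrivial connected reductive group $G^0$ has a nontrivial cocharacter. Along it the trace is $z\mapsto z^{m_1}+\dots+z^{m_n}$, where the integers $m_i$ are not all zero.
\end{proof}

\begin{lemma}\label{lem:coset}
Suppose that $G^0$ fixes no nonzero vector of $W$. If $g\in G$ and the trace is constant on $gG^0$, then $\tr g=0$.
\end{lemma}
\begin{proof}
Let $A\subseteq\End(W)$ be the linear span of $G^0$. It has the faithful semisimple module $W$, so it is a semisimple algebra and each simple $A$-module occurs in $W$. The span $I$ of the elements $h-1$, for $h\in G^0$, is a two-sided ideal of $A$, and $A=I+\Ql\cdot 1$. If $1\notin I$, then $A/I$ is a simple $A$-module on which $G^0$ acts trivially, contrary to the hypothesis. Hence $1\in I$. The linear form $a\mapsto\tr(ga)$ vanishes on $I$ by assumption, so it vanishes at $1$.
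\end{proof}

The next lemma is Serre's $\ell$-adic form of the Chebotarev density theorem \cite{Se68,Se81}.

\begin{lemma}\label{lem:chebotarev}
Let $Z\subset G$ be a Zariski closed subset that is stable under conjugation and contains no connected component of $G$. Then $\{v\notin S:\rho(\Frob_v)\in Z\}$ has density $0$.
\end{lemma}
\begin{proof}
The image $H$ of $\rho$ lies in $\GL_n(K)$ for a finite extension $K/\Q_\ell$, so it is a compact $\ell$-adic Lie group. The Zariski closure of a coset of an open subgroup of $H$ contains a component of $G$. Thus $Z\cap H$ is a closed analytic subset of $H$ with empty interior, and it has Haar measure $0$. Its image in $H/H'$ therefore makes up an arbitrarily small proportion of $H/H'$ when the open normal subgroup $H'$ is small enough. Now apply the Chebotarev density theorem to the finite groups $H/H'$.
\end{proof}

We also need two results on abelian representations. The first is the classification of algebraic Hecke characters, combined with Tate's theorem that Hodge--Tate characters are locally algebraic \cite[Chapters II and III]{Se68}. The second was proved by Henniart \cite{He}, using work of Serre and Waldschmidt.

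\begin{theorem}\label{thm:abelian}
Let $L$ be a number field.
\begin{enumerate}[label=\rm{(\arabic*)}]
\item If $L$ has a real place, then every $\ell$-adic character of $\Gal(\ol{L}/L)$ that is Hodge--Tate at the primes above $\ell$ is a finite order character times an integral power of the cyclotomic character.
\item Let $r$ be a continuous semisimple $\ell$-adic representation of $\Gal(\ol{L}/L)$ with abelian image. Suppose that, at all but finitely many primes, $r$ is unramified and its Frobenius polynomial has coefficients in a fixed number field. Then $r$ is Hodge--Tate at the primes above $\ell$.
\end{enumerate}
\end{theorem}

\subsection{Galois representations of cusp forms on $\GL_3$}
Let $F$ be totally real and let $\pi$ be as in the introduction, of any weight. Let $S$ be a finite set of primes containing those at which $\pi$ is ramified. For $v\notin S$, let $A_v$ be the Satake matrix of $\pi_v$ and put $t_v=\tr A_v$. The Hecke polynomial $P_v$ is the characteristic polynomial of $\N(v)A_v$, so $a_v=\N(v)t_v$. Since $\pi$ is unitary, $\ol{A_v}$ is conjugate to $A_v^{-1}$. This explains the shape of \eqref{eq:hecke}.

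\begin{theorem}[Clozel {\cite[Th\'eor\`eme 3.13]{Cl}}]\label{thm:clozel}
The Hecke field $E$ is a number field. For every $\sigma:E\hookrightarrow\CC$, there is a regular algebraic cuspidal representation ${}^\sigma\pi$ of $\GL_3(\A_F)$ with Hecke polynomials $\sigma(P_v)$.
\end{theorem}

\begin{proposition}\label{prop:hecke}
The field $E$ and the numbers $t_v$ have the following properties.
\begin{enumerate}[label=\rm{(\arabic*)}]
\item $E$ is CM or totally real.
\item $t_v\in\OO_E[1/p]$ for all $v\notin S$. If $\pi$ has weight $0$, then $a_v\in\OO_E$.
\item The estimate \eqref{eq:MS} holds.
\end{enumerate}
\end{proposition}
\begin{proof}
The central character of ${}^\sigma\pi$ is $\sigma\circ\epsilon$. It has finite order, so ${}^\sigma\pi$ is unitary. Hence $\sigma(\tr A_v^{-1})=\ol{\sigma(\tr A_v)}$ for every $\sigma$. The field $E$ is generated by the numbers $\tr A_v$ and $\tr A_v^{-1}$ and the roots of unity $\epsilon(v)$. Part (1) now follows from Lemma~\ref{lem:CM}.

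The number $a_v$ is an eigenvalue of a Hecke operator at $v$ on the cohomology of an arithmetic locally symmetric space \cite[\S 3.5]{Cl}. The coefficients are the algebraic representation determined by the weight of $\pi$. A lattice in the coefficient system gives a finitely generated lattice in cohomology, and the Hecke operator preserves it once $p$ is inverted. With trivial coefficients, the operator preserves integral cohomology. This gives (2).

For (3), fix $\sigma$ and put $\Pi={}^\sigma\pi$, with Satake matrices $B_v$. The Euler product of the partial Rankin--Selberg $L$-function $L(s)=L^S(s,\Pi\times\Pi^\vee)$ converges absolutely for $\operatorname{Re}s>1$. This function continues meromorphically, has a simple pole at $s=1$, and has no other zero or pole on the line $\operatorname{Re}s=1$ \cite{JS,Sh,MW}. As $\Pi$ is unitary,
\[
-\frac{L'(s)}{L(s)}=\sum_{v\notin S}\sum_{m\geq 1}|\tr B_v^m|^2\,\frac{\log\N(v)}{\N(v)^{ms}}.
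\]
The coefficients are nonnegative, so the Wiener--Ikehara theorem applies. Keeping only the terms with $m=1$, we find
\[
\sum_{v\notin S,\ \N(v)\leq x}|\sigma(t_v)|^2\log\N(v)\ll x.
\]
Partial summation yields \eqref{eq:MS}.
\end{proof}

Fix an isomorphism $\CC\simeq\Ql$, and use it to regard $E$ as a subfield of $\Ql$. Part (1) of the next theorem is due to Harris, Lan, Taylor and Thorne \cite{HLTT} and to Scholze \cite{Sc}; our normalization differs from theirs by at most a dual and a Tate twist. Part (2) is due to B\"ockle and Hui \cite{BH}.

\begin{theorem}\label{thm:existence}
After enlarging the finite set $S$, the following hold.
\begin{enumerate}[label=\rm{(\arabic*)}]
\item There is a continuous semisimple representation $\rho_\pi:\Gal(\ol{F}/F)\to\GL_3(\Ql)$, unramified outside $S$, such that $\rho_\pi(\Frob_v)$ and $A_v$ have the same characteristic polynomial for all $v\notin S$.
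\item The representation $\rho_\pi$ is irreducible.
\end{enumerate}
\end{theorem}

The image of $\rho_\pi$ is infinite, by Proposition~\ref{prop:infinite}. We can now determine its Zariski closure.

\begin{proposition}\label{prop:monodromy}
Let $G$ be the Zariski closure of the image of $\rho_\pi$. Then $G^0$ is $\SL_3$ or a conjugate of $\SO_3$, and every component of $G$ has the form $\zeta G^0$ with $\zeta$ a scalar. In particular, the trace is not constant on any component, and every component contains an element with distinct eigenvalues.
\end{proposition}
\begin{proof}
Since $\det\rho_\pi$ has finite order, $G^0\subseteq\SL_3$. The group $G^0$ is connected and nontrivial, so it does not consist of scalars.

Suppose that $G^0$ acts reducibly. As $\rho_\pi$ is irreducible of prime dimension, Clifford's theorem shows that $G^0$ acts through three characters that are either all equal or all distinct. They are not all equal, so $G$ permutes the three eigenlines transitively. The stabilizer of one line in $\Gal(\ol{F}/F)$ is $\Gal(\ol{F}/F')$ for a cubic extension $F'/F$, and it acts on that line by a character $\chi$.

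Let $F^0$ be the fixed field of $\rho_\pi^{-1}(G^0)$. The restriction of $\rho_\pi$ to $\Gal(\ol{F}/F^0)$ is abelian, and its Frobenius polynomials have coefficients in $E$. By Theorem~\ref{thm:abelian}(2), it is Hodge--Tate, and hence so is $\chi$. The field $F'$ has odd degree over $F$, so it has a real place. By Theorem~\ref{thm:abelian}(1), $\chi$ agrees with a power of the cyclotomic character on an open subgroup. The characters on the other two lines are conjugates of $\chi$, so they agree with the same power on an open subgroup. Then $G^0$ consists of scalars, which is a contradiction.

Thus $G^0$ is an irreducible connected subgroup of $\SL_3$, so it is $\SL_3$ or a conjugate of $\SO_3$. In both cases its normalizer in $\GL_3$ is generated by $G^0$ and the scalars. The last assertion follows because $G^0$ contains elements with eigenvalues $z,1,z^{-1}$ for every $z\neq 0$.
\end{proof}

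\section{Proof of Theorem~\ref{thm:nonint}}\label{sec:nonint}

The set $Y$ is stable under conjugation by $G$, so the condition $\rho(\Frob_v)\in Y$ does not depend on the choice of Frobenius element. Let $T$ be the set of primes in the statement of the theorem. For $B\geq 1$, put
\[
T_B:=\{v\notin S:\ |\sigma(t_v)|>B\text{ for some }\sigma:E\hookrightarrow\CC\}.
\]
By \eqref{eq:MS}, there is a constant $C$, independent of $B$, such that for all large $x$,
\[
\#\{v\in T_B:\N(v)\leq x\}\leq\frac{1}{B^2}\sum_{\sigma}\sum_{v\notin S,\ \N(v)\leq x}|\sigma(t_v)|^2\leq\frac{C}{B^2}\cdot\frac{x}{\log x}.
\]
So $T_B$ has upper density at most $C/B^2$.

If $v\in T\setminus T_B$, then $t_v$ belongs to
\[
\Omega_B:=\{b\in\OO_E:\ |\sigma(b)|\leq B\text{ for all }\sigma:E\hookrightarrow\CC\}.
\]
This set is finite, because $\OO_E$ is discrete in $E\otimes_\Q\R$. Therefore
\[
Z_B:=\{g\in Y:\ \tr g\in\Omega_B\}
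\]
is Zariski closed and stable under conjugation. A nonconstant regular function on an irreducible variety over $\Ql$ takes infinitely many values, so $Z_B$ contains no component of $G$. By Lemma~\ref{lem:chebotarev}, $T\setminus T_B$ has density $0$.

Hence $T$ has upper density at most $C/B^2$. Letting $B\to\infty$ proves Theorem~\ref{thm:nonint}. \qed

\begin{corollary}\label{cor:unit}
In the setting of Theorem~\ref{thm:nonint}, suppose that $a_v=\N(v)t_v$ lies in $\OO_E$ for all $v\notin S$. Then for almost all $v$ with $\rho(\Frob_v)\in Y$, there is a prime $\lambda\mid\N(v)$ of $E$ with $\lambda\nmid a_v$.
\end{corollary}
\begin{proof}
After discarding a set of density $0$, we may assume that $\N(v)=p$, that $p$ is unramified in $E$, and that $t_v\notin\OO_E$. Then $a_v\notin p\OO_E$. Since $p\OO_E$ is the intersection of the primes above $p$, one of them does not contain $a_v$.
\end{proof}

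\section{Proof of Theorem~\ref{thm:rank3}}\label{sec:rank3}

We keep the hypotheses of Theorem~\ref{thm:rank3}, and let $Y$ be as in Theorem~\ref{thm:nonint}. Corollary~\ref{cor:unit} provides a prime that does not divide $a_v$. It remains to arrange that the same prime does not divide $\ol{a_v}$.

\subsection{The case where $G^0$ fixes a nonzero vector}
By the Chebotarev density theorem, the set
\[
S_1:=\{v\notin S:\ \rho(\Frob_v)\in G^0\}
\]
has density $1/[G:G^0]$. Let $v\in S_1$. Since $\epsilon$ has finite order, the determinant is trivial on $G^0$, so $\epsilon(v)=1$. Moreover, $1$ is an eigenvalue of $\rho(\Frob_v)$. Evaluating the characteristic polynomial at $1$ gives
\[
1-t_v+\ol{t_v}-1=0,
\]
so $\ol{a_v}=a_v$.

By Lemma~\ref{lem:identity}, we have $G^0\subseteq Y$. So for almost all $v\in S_1$, Corollary~\ref{cor:unit} gives a prime $\lambda\mid\N(v)$ that does not divide $a_v^2=a_v\ol{a_v}$. Thus $S^{\mathrm{ord}}$ has lower density at least $1/[G:G^0]$.

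\subsection{The case where $G^0$ fixes no nonzero vector}
Use a real place to regard $F$ as a subfield of $\R$, and take $\ol{F}\subset\CC$. Complex conjugation is then an element $c\in\Gal(\ol{F}/F)$.

\begin{lemma}\label{lem:c}
The component $\rho(c)G^0$ is contained in $Y$.
\end{lemma}
\begin{proof}
The three eigenvalues of $\rho(c)$ lie in $\{1,-1\}$, so $\tr\rho(c)$ is an odd integer. In particular it is nonzero. By Lemma~\ref{lem:coset}, the trace is not constant on $\rho(c)G^0$.
\end{proof}

Let $F^0$ be the fixed field of $\rho^{-1}(G^0)$. Choose a finite Galois extension $L\subset\CC$ of $\Q$ that contains $F^0$ and $\wt{E}$. Let $\mathcal{P}$ be the set of rational primes $p$ such that
\begin{enumerate}[label=(\arabic*)]
\item $p$ is unramified in $L$ and lies below no prime of $S$;
\item some prime $\mathfrak{P}\mid p$ of $L$ has Frobenius element $c|_L$ in $\Gal(L/\Q)$.
\end{enumerate}
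The set $\mathcal{P}$ has density at least $1/[L:\Q]$. Every $p\in\mathcal{P}$ is $E$-symmetric, by Lemma~\ref{lem:symmetric}.

For each $p\in\mathcal{P}$, choose $\mathfrak{P}$ as in (2) and let $v_p$ be the prime of $F$ below it. The decomposition group of $\mathfrak{P}$ is generated by $c|_L$, which fixes $F$. Hence $\N(v_p)=p$, and $c|_L$ is also the Frobenius element of $\mathfrak{P}$ in $\Gal(L/F)$. It follows that
\[
S_2:=\{v_p:p\in\mathcal{P}\}
\]
has density at least $1/[L:\Q]$ among the primes of $F$. Since $F^0\subseteq L$, it also follows that $\rho(\Frob_v)$ lies in a conjugate of $\rho(c)G^0$ for every $v\in S_2$. By Lemma~\ref{lem:c}, it lies in $Y$.

For almost all $v\in S_2$, Corollary~\ref{cor:unit} now gives a prime $\lambda\mid p$ with $\lambda\nmid a_v$. Conjugating, we get $\ol{\lambda}\nmid\ol{a_v}$. But $\ol{\lambda}=\lambda$, because $p$ is $E$-symmetric. Hence $v\in S^{\mathrm{ord}}$, and $S^{\mathrm{ord}}$ has lower density at least $1/[L:\Q]$. This completes the proof of Theorem~\ref{thm:rank3}. \qed

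\section{Applications of Theorems~\ref{thm:rank3} and~\ref{thm:nonint}}\label{sec:applications}

\subsection{Applications to cusp forms}
We take $\rho=\rho_\pi$. The estimate \eqref{eq:MS} holds by Proposition~\ref{prop:hecke}, and $Y=G$ by Proposition~\ref{prop:monodromy}.

\begin{proof}[Proof of Theorem~\ref{thm:real}]
The hypotheses of Theorem~\ref{thm:rank3} follow from Theorem~\ref{thm:existence}(1), the shape \eqref{eq:hecke} of the Hecke polynomials, and Propositions~\ref{prop:hecke} and~\ref{prop:infinite}. This proves (1), without using the irreducibility of $\rho_\pi$.

For (2), let $p_0$ split completely in $F$ and be inert in $E$. Then $p_0$ is unramified in the compositum of the Galois closures of $F$ and $E$. Every prime with the same Frobenius class in this compositum also splits completely in $F$ and is inert in $E$. Such primes form a set $\mathcal{P}$ of positive density.

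The exceptional primes of $F$ in Corollary~\ref{cor:unit} have density $0$, and every $v$ above $p\in\mathcal{P}$ has norm $p$. So for almost all $p\in\mathcal{P}$, no $v\mid p$ is exceptional. The only prime of $E$ above $p$ is $\lambda=p\OO_E$. Thus $\lambda\nmid a_v$ for every $v\mid p$, and $\lambda\nmid\ol{a_v}$ as well, since $\ol{\lambda}=\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Q}]
By Corollary~\ref{cor:unit}, for almost all $p$ there is a prime $\lambda\mid p$ with $\lambda\nmid a_p$. Then $\ol{\lambda}\nmid\ol{a_p}$. So $\pi$ is ordinary for one maximal parabolic subgroup at $\lambda$ and for the other at $\ol{\lambda}$, which proves (2).

If $p$ is also $E$-symmetric, then $\ol{\lambda}=\lambda$ and $\pi$ is $\lambda$-ordinary at $p$. Together with Lemma~\ref{lem:symmetric}, this proves (1). Part (3) follows from Lemma~\ref{lem:inert} and Theorem~\ref{thm:real}(2).
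\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slope}]
The elements of $G$ with a repeated eigenvalue form a closed subset that is stable under conjugation. It contains no component of $G$, by Proposition~\ref{prop:monodromy}. Lemma~\ref{lem:chebotarev} and Theorem~\ref{thm:nonint} therefore show that, for almost all $p$, the Satake parameters at $p$ are distinct and $t_p\notin\OO_E$.

Fix such a prime $p$. Since $t_p\in\OO_E[1/p]$, there is an embedding $\ol{\Q}\hookrightarrow\ol{\Q}_p$ under which $\ord_p(t_p)<0$. Order the Satake parameters so that the valuations $s_i=\ord_p(\alpha_i)$ satisfy $s_1\leq s_2\leq s_3$. The sum of the $\alpha_i$ is $t_p$, so $s_1<0$. Their product is the root of unity $\epsilon(p)$, so $s_1+s_2+s_3=0$, and hence $s_3>0$. Therefore
\[
\ord_p(p^{k+1}\alpha_1)=k+1+s_1<k+1\quad\text{and}\quad\ord_p(p^{k+1}\alpha_1\alpha_2)=k+1-s_3<k+1.
\]
The refinement $(\alpha_1,\alpha_2,\alpha_3)$ is regular and has non-critical slope.
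\end{proof}

\subsection{Application to varieties}

\begin{proof}[Proof of Theorem~\ref{thm:geom}]
Let $S$ consist of the primes of bad reduction, the primes above $\ell$, and the exceptions to condition (1). We may assume that $E$ is generated by the coefficients of the $P_v$ with $v\notin S$. Put $\rho=V(1)^\vee$. If $\beta_1,\beta_2,\beta_3$ are the eigenvalues of $\rho(\Frob_v)$, then the roots of $P_v$ are the $\N(v)\beta_i$.

By Deligne's theorem \cite{De}, the $\N(v)\beta_i$ are algebraic integers, and the $\beta_i$ have absolute value $1$ under every complex embedding. Hence $\N(v)t_v\in\OO_E$ and $|\sigma(t_v)|\leq 3$ for all $\sigma$. This gives hypotheses (2) and (3) of Theorem~\ref{thm:rank3}, and hypothesis (4) is assumed.

Every complex embedding sends $\beta_i^{-1}$ to the complex conjugate of the image of $\beta_i$. The field $E$ is generated by the numbers $\sum_i\beta_i$, $\sum_i\beta_i^{-1}$ and $\beta_1\beta_2\beta_3$, as $v$ varies. By Lemma~\ref{lem:CM}, it is CM or totally real, and $\sum_i\beta_i^{-1}=\ol{t_v}$. The character $\det\rho$ is Hodge--Tate by Faltings's theorem \cite{Fa}. By Theorem~\ref{thm:abelian}(1), it is a finite order character times a power of the cyclotomic character. That power is trivial, since $|\beta_1\beta_2\beta_3|=1$. Thus hypothesis (1) holds too, and $P_v$ has the shape \eqref{eq:hecke}.

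By Theorem~\ref{thm:rank3}, the set $S^{\mathrm{ord}}$ has positive lower density. For $v\in S^{\mathrm{ord}}$ and a suitable $\lambda\mid\N(v)$, the coefficients of $X^3,X^2,X,1$ in $P_v$ have valuations $0,0,1,3$. The roots of $P_v$ then have valuations $0,1,2$.
\end{proof}

\appendix

\section{The Galois representation of a cusp form has infinite image}

We give a proof that needs no information on $\rho_\pi$ at the primes above $\ell$. It is the usual comparison of two functional equations, as used by Deligne and Serre \cite{DS}.

\begin{proposition}\label{prop:infinite}
Let $F$ be totally real and let $\pi$ be a regular algebraic cuspidal representation of $\GL_3(\A_F)$ with central character of finite order. Then $\rho_\pi$ has infinite image.
\end{proposition}
\begin{proof}
Suppose that the image is finite. Through $\CC\simeq\Ql$, the representation $\rho_\pi$ becomes an Artin representation $r$ with
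\[
L^S(s,\pi)=L^S(s,r)\quad\text{and}\quad L^S(s,\pi^\vee)=L^S(s,r^\vee).
\]
These functions are meromorphic and satisfy functional equations, by Godement--Jacquet \cite{GJ} for $\pi$ and by Brauer's theorem for $r$. Dividing one functional equation by the other gives an identity between local $\gamma$-factors:
\begin{equation}\label{eq:gamma}
\Phi(s):=\prod_{w\mid\infty}\frac{\gamma(s,\pi_w)}{\gamma(s,r_w)}=\prod_{w\in S}\frac{\gamma(s,r_w)}{\gamma(s,\pi_w)}.
\end{equation}
At a real place, $\gamma(s)$ equals $L(1-s)/L(s)$ times a function without zeros or poles, since the local representations there are self-dual. At a place above $p$, it is a nonzero rational function of $p^{-s}$.

We first compute $\Phi$. Let $\pi$ have weight $(k_w,0,-k_w)$ at the real place $w$. Then
\[
L(s,\pi_w)=\Gamma_\CC(s+k_w+1)\,\Gamma_\R(s+e_w)\qquad\text{for some }e_w\in\{0,1\}.
\]
Up to a nonzero constant, this is
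\[
s(s+1)\cdots(s+k_w)\,\Gamma_\R(s)\,\Gamma_\R(s+1)\,\Gamma_\R(s+e_w).
\]
The factor $L(s,r_w)$ is a product of three terms $\Gamma_\R(s+e)$ with $e\in\{0,1\}$. Put
\[
\tau(s):=\frac{\Gamma_\R(1-s)}{\Gamma_\R(s)}\cdot\frac{\Gamma_\R(s+1)}{\Gamma_\R(2-s)}.
\]
By the reflection formula, $\tau$ has simple zeros at the even integers, simple poles at the odd integers, and no other zeros or poles. It follows that
\begin{equation}\label{eq:phi}
\Phi(s)=u(s)\,\tau(s)^h\prod_{w\mid\infty}\prod_{j=0}^{k_w}\frac{1-s+j}{s+j}
\end{equation}
for some $h\in\Z$ and some entire function $u$ without zeros. In particular, all zeros and poles of $\Phi$ are real.

The right side of \eqref{eq:gamma} is a finite product $\prod_pR_p(p^{-s})$, where each $R_p$ is a rational function. Suppose that $R_p(p^{-s})$ has a zero or a pole at $s_0$. It then has one at every point of the infinite set $\Lambda=\{s:p^{-s}=p^{-s_0}\}$. For $p'\neq p$, the number $\log p/\log p'$ is irrational, so $s\mapsto(p')^{-s}$ is injective on $\Lambda$. Hence the other factors have only finitely many zeros and poles in $\Lambda$. This gives $\Phi$ a non-real zero or pole, which is impossible. So $\Phi$ has no zeros or poles at all.

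Evaluating \eqref{eq:phi} at large integers now forces $h=0$. But then \eqref{eq:phi} shows that $\Phi$ has a pole at $s=0$, which is a contradiction.
\end{proof}

\begin{thebibliography}{HLTT}

\bibitem[ACC+]{ACC} P.~Allen, F.~Calegari, A.~Caraiani, T.~Gee, D.~Helm, B.~Le~Hung, J.~Newton, P.~Scholze, R.~Taylor, and J.~Thorne, \emph{Potential automorphy over CM fields}, Ann. of Math. (2) \textbf{197} (2023), 897--1113.

\bibitem[AGG]{AGG} A.~Ash, D.~Grayson, and P.~Green, \emph{Computations of cuspidal cohomology of congruence subgroups of $\SL(3,\Z)$}, J. Number Theory \textbf{19} (1984), 412--436.

\bibitem[APS]{APS} A.~Ash, D.~Pollack, and G.~Stevens, \emph{Rigidity of $p$-adic cohomology classes of congruence subgroups of $\GL(n,\Z)$}, Proc. Lond. Math. Soc. (3) \textbf{96} (2008), 367--388.

\bibitem[BW]{BW} D.~Barrera Salazar and C.~Williams, \emph{Parabolic eigenvarieties via overconvergent cohomology}, Math. Z. \textbf{299} (2021), 961--995.

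\bibitem[BH]{BH} G.~B\"ockle and C.-Y.~Hui, \emph{Weak abelian direct summands and irreducibility of Galois representations}, Math. Ann. (2025).

\bibitem[Cl]{Cl} L.~Clozel, \emph{Motifs et formes automorphes: applications du principe de fonctorialit\'e}, Automorphic forms, Shimura varieties, and $L$-functions, Vol.~I, Academic Press, 1990, 77--159.

\bibitem[De]{De} P.~Deligne, \emph{La conjecture de Weil. I}, Publ. Math. IH\'ES \textbf{43} (1974), 273--307.

\bibitem[DS]{DS} P.~Deligne and J.-P.~Serre, \emph{Formes modulaires de poids $1$}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{7} (1974), 507--530.

\bibitem[Disc]{Disc} \emph{A positive proportion of primes are ordinary for Ramanujan's discriminant}, preprint, arXiv:2612.16169 (2026).

\bibitem[Fa]{Fa} G.~Faltings, \emph{$p$-adic Hodge theory}, J. Amer. Math. Soc. \textbf{1} (1988), 255--299.

\bibitem[vGT]{vGT} B.~van Geemen and J.~Top, \emph{A non-selfdual automorphic representation of $\GL_3$ and a Galois representation}, Invent. Math. \textbf{117} (1994), 391--401.

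\bibitem[GJ]{GJ} R.~Godement and H.~Jacquet, \emph{Zeta functions of simple algebras}, Lecture Notes in Math. \textbf{260}, Springer, 1972.

\bibitem[HLTT]{HLTT} M.~Harris, K.-W.~Lan, R.~Taylor, and J.~Thorne, \emph{On the rigid cohomology of certain Shimura varieties}, Res. Math. Sci. \textbf{3} (2016), Paper No.~37.

\bibitem[He]{He} G.~Henniart, \emph{Repr\'esentations $\ell$-adiques ab\'eliennes}, S\'eminaire de Th\'eorie des Nombres, Paris 1980--81, Progr. Math. \textbf{22}, Birkh\"auser, 1982, 107--126.

\bibitem[Hi]{Hi} H.~Hida, \emph{Control theorems of $p$-nearly ordinary cohomology groups for $\SL(n)$}, Bull. Soc. Math. France \textbf{123} (1995), 425--475.

\bibitem[JS]{JS} H.~Jacquet and J.~Shalika, \emph{On Euler products and the classification of automorphic representations. I, II}, Amer. J. Math. \textbf{103} (1981), 499--558 and 777--815.

\bibitem[LW]{LW} D.~Loeffler and C.~Williams, \emph{$p$-adic $L$-functions for $\GL(3)$}, arXiv:2111.04535.

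\bibitem[Mi]{Mi} K.~Miagkov, \emph{Potential automorphy of certain non self-dual $3$-dimensional Galois representations}, preprint.

\bibitem[MW]{MW} C.~M{\oe}glin and J.-L.~Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{22} (1989), 605--674.

\bibitem[Og]{Og} A.~Ogus, \emph{Hodge cycles and crystalline cohomology}, Hodge cycles, motives, and Shimura varieties, Lecture Notes in Math. \textbf{900}, Springer, 1982, 357--414.

\bibitem[Qi]{Qi} L.~Qian, \emph{Potential automorphy for $\GL_n$}, Invent. Math. \textbf{231} (2023), 1239--1275.

\bibitem[Ra]{Ra} D.~Ramakrishnan, \emph{An exercise concerning the selfdual cusp forms on $\GL(3)$}, Indian J. Pure Appl. Math. \textbf{45} (2014), 777--785.

\bibitem[Sar]{Sar} P.~Sarnak, \emph{Maass cusp forms with integer coefficients}, A panorama of number theory or the view from Baker's garden, Cambridge Univ. Press, 2002, 121--127.

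\bibitem[Saw]{Saw} W.~Sawin, \emph{Ordinary primes for Abelian surfaces}, C. R. Math. Acad. Sci. Paris \textbf{354} (2016), 566--568.

\bibitem[Sc]{Sc} P.~Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. (2) \textbf{182} (2015), 945--1066.

\bibitem[Se68]{Se68} J.-P.~Serre, \emph{Abelian $\ell$-adic representations and elliptic curves}, Benjamin, 1968.

\bibitem[Se81]{Se81} J.-P.~Serre, \emph{Quelques applications du th\'eor\`eme de densit\'e de Chebotarev}, Publ. Math. IH\'ES \textbf{54} (1981), 123--201.

\bibitem[Sh]{Sh} F.~Shahidi, \emph{On certain $L$-functions}, Amer. J. Math. \textbf{103} (1981), 297--355.

\bibitem[Su]{Su} J.~Suh, \emph{Ordinary primes in Hilbert modular varieties}, Compos. Math. \textbf{156} (2020), 647--678.

\bibitem[WZ]{WZ} T.~Wang and P.~Zhang, \emph{Ordinary primes for $\GL_2$-type abelian varieties and weight $2$ modular forms}, preprint (2025).

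\end{thebibliography}

\end{document}
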